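\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pee}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\Xn}{X^{[n]}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\NH}{N_{\rm Hilb}}
\newcommand{\NS}{N_{\rm Sym}}

\begin{document}
\title[Hilbert--Chow morphisms and Manin's conjecture]
{Hilbert--Chow morphisms over finite fields and Manin's conjecture}
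\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count rational curves on the Hilbert scheme of $n$ points of a split rational surface over a large finite field. For every $n$, and for curve classes in an open cone, their number is asymptotic to the number of orbifold curves on the symmetric product, and both numbers are given by Peyre's constant. This is a counting form of the crepant resolution correspondence, and it proves the all-the-heights version of Manin's conjecture in that cone. The proof combines the stable homology of Hurwitz spaces, computed by Landesman and Levy, with a sieve on a toric model of the surface that is uniform in the source curve.
\end{abstract}

\maketitle

\section{\bf Introduction}

The crepant resolution conjectures of Ruan \cite{Ruan} and Bryan--Graber \cite{BG} say that an orbifold and a crepant resolution of it have the same curve counts. The basic example is the Hilbert--Chow morphism $\Xn \to X^{(n)}$, from the Hilbert scheme of $n$ points on a surface $X$ to the symmetric product. Li and Qin \cite{LQ} proved Ruan's conjecture for this morphism when $X$ is simply connected. Nesterov \cite{Nes} treated all projective surfaces and all genera. Both papers concern virtual counts in the contracted curve classes.

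Over a finite field, one can count the curves themselves. A rational curve on $\Xn$ over $\F_q$ is a rational point over $K = \F_q(t)$, and the number of such points is predicted by the conjectures of Batyrev, Manin and Peyre \cite{BM, Pey}. Their extensions to stacks \cite{ESZ, DY} suggest that the orbifold $[X^n/S_n]$ should give the same answer.

We prove both predictions, for all $n$, in an open cone of curve classes. Call a surface $X$ over $\F_q$ {\it split rational} if it is obtained from a split smooth projective toric surface by successively blowing up $\F_q$-points. Let $\rho$ be its Picard number. A curve class on $\Xn$ is a pair $\beta = (\alpha, b)$, where $\alpha \in \Pic(X)^\vee$ and $b \in 2\Z$ is the degree on the exceptional divisor. Its anticanonical degree is $\deg \beta = \alpha(-K_X)$. Let $\NH(\beta)$ be the number of morphisms $\Pee^1 \to \Xn$ of class $\beta$ outside a fixed thin set. Let $\NS(\beta)$ be the corresponding number for $[X^n/S_n]$, where $b$ is now the total age of the orbifold points. Both are made precise in Definition~\ref{counts}. Peyre's constant is
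\begin{equation} \label{tau}
\tau(\Xn) = \frac{q^{2n}}{(1-q^{-1})^{\rho+1}} \prod_v (1-q_v^{-1})^{\rho+1} \, \frac{\# \Xn(\F_v)}{q_v^{2n}},
\end{equation}
where $v$ runs over the places of $K$, and $q_v$ is the order of the residue field $\F_v$.

\begin{theorem} \label{main}
For every $n \ge 2$ there is a number $q_0(n)$ with the following property. Let $q > q_0(n)$ be a power of a prime $p > n$, and let $X$ be a split rational surface over $\F_q$. Then there is a nonempty open convex cone $\cC$ of real curve classes on $\Xn$ such that
$$
\NH(\beta) \, \sim \, \NS(\beta) \, \sim \, \tau(\Xn) \, q^{\deg \beta}
$$
as the integral class $\beta$ tends to infinity in any closed subcone of $\cC \cup \{0\}$. If $X$ is toric with boundary curves $D_i$, one can take
$\cC = \{ (\alpha, b) \,|\, 0 < b < \alpha(D_i) \text{ for all } i \}$.
\end{theorem}

The field $\F_q$ is fixed in this limit, and $q_0(n)$ does not depend on the surface. For $n = 2$, Manin's conjecture for the Hilbert scheme of the plane was proved over function fields by M\^anz\u{a}\c{t}eanu \cite{Man}. See \cite{Sch, LeR, KT} for $n=2$ over $\mathbb Q$, and \cite{Gui} for cubic points. We know of no earlier published asymptotic formula for $\NH(\beta)$ that is valid for all $n$. For $n = 1$, we refer to \cite{Bou} for toric varieties and to \cite{BFG, DLTT} for del Pezzo surfaces.

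Theorem~\ref{main} does not settle Manin's conjecture in its original form, which sums over the whole nef cone of curves. For the plane and $\alpha$ of degree $d$, our cone is $0 < b < d$, whereas the nef cone reaches values of $b$ of order $d\sqrt n$ (see \cite{Hui} in characteristic zero). The remaining classes involve special divisors on covers of $\Pee^1$, and we do not treat them.

The proof rests on two ingredients. A general rational curve on $\Xn$ is a degree $n$ cover $C \to \Pee^1$ together with a map $C \to X$. For fixed $C$, the number of maps involves the $\rho$-th power of the class number $h_C$. So the first ingredient is an average over covers. Let $\cH_m$ be the set of isomorphism classes of degree $n$ covers $\pi: C \to \Pee^1$ over $\F_q$, with $C$ smooth and projective, whose geometric monodromy group is $S_n$ and whose discriminant has degree $m$. If $C$ has genus $g$, then $m = 2g-2+2n$. Put $L_C = h_C/q^g$ and $A_v = \F_q(C) \otimes_K K_v$. For a function $\Phi$ on $\cH_m$, put
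$$
\langle \Phi \rangle_m = q^{-m} \sum_{C \in \cH_m} \frac{\Phi(C)}{\# \Aut(C/\Pee^1)}.
$$

\begin{theorem} \label{average}
Let $n$ and $q$ be as in Theorem~\ref{main}. Let $u \ge 0$ be an integer, and let $\psi$ be a local function with $\psi(A) = 1 + O(q_v^{-2})$ for all \'etale $K_v$-algebras $A$ of degree $n$. Then, as $m \to \infty$ through even integers,
$$
\Big \langle L_C^u \prod_v \psi(A_v) \Big \rangle_m \longrightarrow
\frac{1}{1-q^{-1}} \prod_v (1-q_v^{-1}) \sum_{A/K_v} \frac{L(A)^u \psi(A)}{q_v^{\Delta(A)} \, \# \Aut A}.
$$
\end{theorem}

Local functions, the Euler factor $L(A)$ and the discriminant exponent $\Delta(A)$ are defined in Sect.~3. The case $u = 0$, $\psi = 1$ is the function field form of Bhargava's conjecture \cite{Bha}, which is due to Landesman and Levy \cite{LL}. We deduce Theorem~\ref{average} from their computation of the stable homology of Hurwitz spaces. To see the splitting of places, we add a growing number of framed marked points. This is possible because their stable range does not depend on the number of colors of points.

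The second ingredient is a count of the maps $C \to X$ according to the total $\delta$-invariant of the image of $C$ in $\Pee^1 \times X$. The error term has to be uniform in $C$, whose genus is comparable to the degree of the map. We obtain it by passing to a toric model of $X$ and applying a sieve in the style of Ekedahl and Poonen \cite{Eke, Poo}. The Euler product that results is identified with \eqref{tau} by a local McKay correspondence, observed for the affine plane by Wood and Yasuda \cite{WY}.

Sect.~2 describes rational curves on $\Xn$ in terms of covers. Sect.~3 deals with the local points of $[X^n/S_n]$. Sect.~4 states the conjecture and defines the cone. Theorem~\ref{average} is proved in Sect.~5. Maps from a fixed cover are counted in Sect.~6, and Theorem~\ref{main} is proved in Sect.~7.

\medskip\noindent
{\bf Conventions}: Throughout, $p > n \ge 2$. For a place $v$ of $K$, we write $\cO_v$ for the valuation ring of $K_v$ and $\varpi_v$ for a uniformizer. The valuation $v$ is extended to $\overline K_v$ with $v(\varpi_v) = 1$. Implied constants may depend on $n$, $q$, $X$, on the chosen closed subcone, and on $u$ and the constant in the hypothesis on $\psi$. They never depend on $C$, $v$ or $\beta$.

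\section{\bf Rational curves on Hilbert schemes of points}

Let $X$ be a split rational surface over $\F_q$. By Fogarty \cite{Fog}, the scheme $\Xn$ is smooth of dimension $2n$, and
$$
\Pic(\Xn) = \Pic(X) \oplus \Z \cdot \det \cO^{[n]}.
$$
Here $\cO^{[n]}$ is the tautological rank $n$ algebra, and a line bundle on $X$ is sent to the pullback of its norm on $X^{(n)}$. The exceptional divisor has class $-2c_1(\cO^{[n]})$. The Hilbert--Chow morphism is crepant \cite{KuT}, so $K_X$ is sent to $K_{\Xn}$. The {\it class} of a morphism $f: \Pee^1 \to \Xn$ is the pair $(\alpha, b)$, where $\alpha$ records the degrees of $f$ on $\Pic(X)$ and $b = -2 \deg f^*\cO^{[n]}$.

Let $C \in \cH_m$, and let $\varphi: C \to X$ be a morphism. Its {\it class} is the element $M \mapsto \deg \varphi^*M$ of $\Pic(X)^\vee$. Put
$$
\delta(\varphi) = \dim_{\F_q} \operatorname{coker}\big(\cO_{\Pee^1 \times X} \to (\pi, \varphi)_*\cO_C\big)
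$$
if $(\pi, \varphi)$ is birational onto its image, and $\delta(\varphi) = \infty$ otherwise.

We say that $f: \Pee^1 \to \Xn$ has {\it full monodromy} if its generic point corresponds to a single point of degree $n$ of $X_K$, whose Galois group over $\overline \F_q(t)$ is $S_n$.

\begin{lemma} \label{dictionary}
Morphisms $f: \Pee^1 \to \Xn$ of class $(\alpha, b)$ with full monodromy correspond bijectively to isomorphism classes of pairs $(C, \varphi)$, where $C \in \cH_m$ for some $m$, the map $\varphi: C \to X$ has class $\alpha$, and $m + 2\delta(\varphi) = b$. Such a pair has no nontrivial automorphisms.
\end{lemma}
\begin{proof}
A morphism $f$ with full monodromy is an integral curve $Z \subset \Pee^1 \times X$ of degree $n$ over $\Pee^1$, with geometric monodromy group $S_n$. Giving $Z$ is the same as giving its normalization $C$ with the birational map $C \to Z$. An automorphism of $C$ that commutes with this map is trivial. The norms of a line bundle from $Z$ and from $C$ agree, which identifies $\alpha$. The sheaf $f^*\cO^{[n]}$ is the direct image of $\cO_Z$, which has colength $\delta(\varphi)$ in $\pi_*\cO_C$. Since $\deg \pi_*\cO_C = -m/2$, we get $b = m + 2\delta(\varphi)$.
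\end{proof}

We also need G\"ottsche's formula \cite{Got}. For a power $Q$ of $q$,
\begin{equation} \label{gottsche}
\sum_{n \ge 0} \# \Xn(\F_Q) \, T^n = \exp \sum_{e, f \ge 1} \frac{\# X(\F_{Q^f})}{f} \, Q^{(e-1)f} \, T^{ef}.
\end{equation}
It holds over every finite field. Indeed, the cell decomposition of the punctual Hilbert scheme exists over any field \cite{ES, CV}. It shows that the ideals of finite colength in $\F_Q[[x, y]]$ have generating function $\prod_{e \ge 1} (1 - Q^{e-1}T^e)^{-1}$. One then takes the product over the closed points of $X$.

\section{\bf Local points of the orbifold $[X^n/S_n]$}

A point of $[X^n/S_n]$ over a field is an \'etale algebra $A$ of degree $n$ together with a point of $X(A)$. Let $A$ be such an algebra over $K_v$, with maximal order $\cO_A$. We index the factors of $A$ by $w$, and write $\cO_w$, $\F_w$ and $q_w$ for their valuation rings, residue fields and residue cardinalities. Let $\Delta(A)$ be the valuation of the discriminant of $\cO_A$, and put
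$$
L(A) = (1-q_v^{-1}) \prod_w (1-q_w^{-1})^{-1}.
$$
A {\it local function} is a complex-valued function of the pairs $(K_v, A)$ that is invariant under $\F_q$-isomorphisms of pairs. In particular it treats all places of a given degree alike.

Since $p > n$, the algebra $A$ is tame. So the isomorphism classes of algebras correspond to the conjugacy classes of pairs
\begin{equation} \label{pairs}
(\sigma, \gamma) \in S_n \times S_n, \qquad \sigma \gamma \sigma^{-1} = \gamma^{q_v},
\end{equation}
where $\sigma$ is a Frobenius element and $\gamma$ generates inertia. The group $\Aut A$ is the centralizer of the pair, and $\Delta(A)$ is $n$ minus the number of cycles of $\gamma$. This number is also the age of $\gamma$ acting on $X^n$.

The elements $\gamma^{q_v}$ and $\gamma$ are conjugate. Hence there are exactly $n!$ pairs \eqref{pairs} with $\gamma$ of a given cycle type $\lambda$. It follows that the weights $1/\# \Aut A$ form a probability measure $\nu_{v, \lambda}$ on the algebras of inertia type $\lambda$. For all $A$ we have $L(A) = 1 + O(q_v^{-1})$. For unramified $A$ we have
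$$
L(A) = 1 + (\#{\rm Fix}(\sigma) - 1)\, q_v^{-1} + O(q_v^{-2}).
$$
A random permutation has one fixed point on average, so
\begin{equation} \label{meanL}
\sum_{A \text{ unramified}} \frac{L(A)^u}{\# \Aut A} = 1 + O(q_v^{-2}).
\end{equation}

Let $\mu$ be the canonical measure on $X(A) = X(\cO_A)$. It gives mass $q_v^{-2nj}$ to each residue class modulo $\varpi_v^j$, and its total mass is $\prod_w \# X(\F_w)/q_w^2$. For $\varphi \in X(\cO_A)$, let $\delta_v(\varphi)$ be the $\cO_v$-length of the quotient of $\cO_A$ by the coordinate ring of its image in $X_{\cO_v}$. Then a global map satisfies $\delta(\varphi) = \sum_v \delta_v(\varphi) \deg v$.

\begin{lemma} \label{collision}
We have $\mu\{\delta_v > 0\} = O(q_v^{-2})$ and $\mu\{\delta_v = \infty\} = 0$.
\end{lemma}
\begin{proof}
By Nakayama's lemma, $\delta_v = 0$ exactly when $\varphi$ embeds the fiber $\operatorname{Spec} \cO_A/\varpi_v$ in $X_{\F_v}$. This can fail in three ways:
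\begin{itemize}
\item two closed points of the fiber have the same image;
\item the image of a point $w$ is defined over a proper subfield of $\F_w$ containing $\F_v$;
\item the derivative of $\varphi$ vanishes at a ramified point.
\end{itemize}
Each event has measure $O(q_v^{-2})$ because $\dim X = 2$. If $\delta_v = \infty$, then two of the $n$ geometric generic points have the same image. This is a proper algebraic condition, so it has measure zero.
\end{proof}

The next identity is the local McKay correspondence (compare \cite{WY}).

\begin{lemma} \label{mckay}
$\displaystyle \sum_{A/K_v} \frac{\mu(X(\cO_A))}{q_v^{\Delta(A)} \, \# \Aut A} = \frac{\# \Xn(\F_v)}{q_v^{2n}}$.
\end{lemma}
\begin{proof}
Put $Q = q_v$. The tame field extensions with ramification index $e$ and residue degree $f$ have $\Delta = (e-1)f$, and the sum of $1/\# \Aut$ over them is $1/f$. So the left side is the coefficient of $T^n$ in
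$$
\exp \sum_{e, f \ge 1} \frac{\# X(\F_{Q^f})}{f} \, Q^{-(e-1)f - 2f} \, T^{ef}.
$$
This is \eqref{gottsche} with $T$ replaced by $T/Q^2$.
\end{proof}

\section{\bf The conjecture of Batyrev, Manin and Peyre}

Fix a morphism $\epsilon: X \to S$ that is a composite of blow-ups of $\F_q$-points, where $S$ is a split smooth projective toric surface. If $X$ is toric, take $S = X$. Let $X^\circ$ be the preimage of the open torus.

\begin{definition} \label{counts}
For $C \in \cH_m$, let $M(C, \alpha)$ be the number of morphisms $\varphi: C \to X$ of class $\alpha$ whose image meets $X^\circ$. Let $M_j(C, \alpha)$ be the number of those with $\delta(\varphi) = j$. For $\beta = (\alpha, b)$, put
$$
\NS(\beta) = \sum_{C \in \cH_b} \frac{M(C, \alpha)}{\# \Aut(C/\Pee^1)}.
$$
Let $\NH(\beta)$ be the number of morphisms $\Pee^1 \to \Xn$ of class $\beta$ that have full monodromy and meet $(X^\circ)^{[n]}$.
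\end{definition}

The points of $\Xn(K)$ left out by this definition form a thin set. Apart from a proper closed subset, they lift either to $X^n/H$ for a proper subgroup $H \subset S_n$, or to the constant quadratic twist of the double cover $X^n/A_n \to X^{(n)}$. By Lemma~\ref{dictionary},
\begin{equation} \label{NHsum}
\NH(\beta) = \sum_{j \ge 0} \, \sum_{C \in \cH_{b-2j}} \frac{M_j(C, \alpha)}{\# \Aut(C/\Pee^1)}.
\end{equation}

Peyre's all-the-heights form of Manin's conjecture \cite{Pey} makes the following prediction; see \cite{LT} for the function field setting.

\begin{conjecture}
After a thin set is removed, the number of morphisms $\Pee^1 \to \Xn$ of class $\beta$ is asymptotic to $\tau(\Xn) q^{\deg \beta}$, as $\beta$ tends to infinity in a closed cone lying in the interior of the nef cone of curves.
\end{conjecture}

The conjecture is usually stated under a positivity hypothesis on the anticanonical class. We do not need one in our cone, which we now define. Let $D_1, \ldots, D_r$ be the boundary curves of $S$ in cyclic order. Let $E_1, \ldots, E_\ell$ be the irreducible exceptional curves of $\epsilon$. Then $\rho = r-2+\ell$, and $K_X = \epsilon^*K_S + \sum_l a_l E_l$ with $a_l \ge 1$. Put
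$$
d_i = \alpha(\epsilon^*D_i), \qquad d = \sum_i d_i, \qquad e_l = \alpha(E_l),
$$
so that $\deg \beta = d - \sum_l a_l e_l$. For $\kappa \ge 1$, let
\begin{equation} \label{cone}
\cC_\kappa = \Big\{ (\alpha, b) \,\Big|\, b > 0, \;\; e_l > b \text{ for all } l, \;\; d_i > b + \kappa \sum_l e_l \text{ for all } i \Big\}.
\end{equation}
This cone is open and convex. It is nonempty, because $b$ and the $e_l$ can be chosen freely, and the restriction of $\alpha$ to $\Pic(S)$ can be a large multiple of an ample class. We will prove Theorem~\ref{main} with $\cC = \cC_\kappa$ for the constant $\kappa$ chosen in Subsection~6.4. If $X$ is toric, then $\ell = 0$ and $\kappa$ plays no role.

\section{\bf Averages over covers of the projective line}

\subsection{Racks and their Hurwitz spaces}

Let $c$ be a finite right $S_n$-set with a map $\chi: c \to S_n$ such that $\chi(xg) = g^{-1}\chi(x)g$. This makes $c$ a rack. The braid group on $N$ strands acts on $c^N$ by the moves
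$$
(\ldots, x, y, \ldots) \longmapsto (\ldots, y, x\chi(y), \ldots),
$$
which preserve the {\it product} $\chi(x_1) \cdots \chi(x_N)$. By these moves and their inverses, any one entry can be carried to any position without being changed.

Let $c_1, \ldots, c_s$ be the orbits of $c$. We always assume that $c_1$ is the class of transpositions and that $\chi|_{c_1}$ is the inclusion. Fix positive integers $n_1, \ldots, n_s$ with sum $N$. Consider the tuples that have $n_i$ entries in $c_i$ and whose images under $\chi$ generate $S_n$. They define a finite covering space ${\rm CHur}^c_{n_1, \ldots, n_s}$ of the space ${\rm Conf}_{n_1, \ldots, n_s}$ of configurations in $\mathbb C$ with $n_i$ points of color $i$.

\begin{theorem}[Landesman--Levy] \label{LL}
There are constants $I, J \ge 1$, depending only on $n$, such that for every component $Z$ of ${\rm CHur}^c_{n_1, \ldots, n_s}$, the map
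$$
H_i(Z; \mathbb Q) \to H_i({\rm Conf}_{n_1, \ldots, n_s}; \mathbb Q)
$$
is an isomorphism whenever $n_1 > Ii + J$.
\end{theorem}

This is a special case of \cite[Theorem~1.4.6]{LL}. That theorem applies to any finite rack. Its constants depend only on $\# c_1$ and on the orders of the elements of $c_1$ acting on $c$, which are at most $2$ here. Its target is a component of the Hurwitz space of the quotient rack $c/c_1$. In our case $c/c_1$ is the trivial rack on the set of orbits, so the target is the colored configuration space.

We also need to know the components. The argument is the classical one, but we need a bound that is independent of $c$ and of $n_2, \ldots, n_s$.

\begin{lemma} \label{connected}
Let $n_1 \ge n^2 + 2n$. Then taking the product is a bijection from the set of components of ${\rm CHur}^c_{n_1, \ldots, n_s}$ to the set of permutations whose sign is the one determined by $n_1, \ldots, n_s$.
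\end{lemma}
\begin{proof}
Let $(a, a)$ be an adjacent pair of equal entries from $c_1$. Since $a^2 = 1$, this pair can be moved past any entry $y$ with nothing changed. We can also move $y$ past the pair so that the pair is conjugated by $\chi(y)$ and $y$ is unchanged. Hence the pair can be conjugated by any element of the group generated by the other entries, leaving those entries as they are.

Suppose that a tuple generates $S_n$ and has at least $n^2$ entries in $c_1$. Then some $a \in c_1$ occurs three times. Carry two copies to the left end. The other entries still include $a$, so they still generate $S_n$, and we can replace $(a, a)$ by any pair of equal transpositions. Repeating this $n-1$ times, we make the tuple begin with the block
$$
B = \big((1\,2), (1\,2), \ldots, (n-1\; n), (n-1\; n)\big).
$$

Now take an entry $y \notin c_1$ and carry it to the position just after $B$. At least $n^2$ entries from $c_1$ lie to its right, so two of them are equal. Bring these together, use $B$ to conjugate them to any desired pair $(a, a)$, and place them just after $y$. Two braid moves turn $(y, a)$ into $(ya, a')$ with $a' \in c_1$. The number of entries from $c_1$ to the right of $y$ has not changed, so we can repeat this until $y$ is a chosen representative of its orbit. We then leave $y$ in place, and treat the next entry outside $c_1$ in the same way.

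In the end the entries outside $c_1$ form a fixed sequence. After moving $B$ past them, we are left with this sequence followed by $n_1$ transpositions that generate $S_n$. Tuples of transpositions that generate $S_n$ and have a given length and product form one braid orbit \cite{Klu}. This proves injectivity. For surjectivity, note that every permutation of the correct sign is a product of exactly $n_1 - 2(n-1)$ transpositions.
\end{proof}

\subsection{Hurwitz schemes with framed points}

Put $q_0(n) = (4 \cdot n!)^{2I}$, and assume from now on that $q > q_0(n)$.

Let $\Phi$ be a function of a collection $(A_v)_v$ of local algebras that depends on only finitely many places. Define
$$
\langle \Phi \rangle_m^{\rm loc} = q^{-m} \sum_{(\lambda_v)} \int \Phi \; \prod_v d\nu_{v, \lambda_v}.
$$
The sum is over all assignments of inertia types $\lambda_v$ with total discriminant degree $\sum_v \Delta(\lambda_v) \deg v = m$.

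\begin{proposition} \label{equidist}
Let $m$ be even. Let $f_1, \ldots, f_h$ be positive integers with sum $k \le \sqrt m$, where $h \ge 0$. Let $\psi_0, \ldots, \psi_h$ be local functions bounded by $1$, and put
$$
\Phi = \psi_0(A_\infty) \sum_{v_1, \ldots, v_h} \, \prod_{i=1}^h \psi_i(A_{v_i}),
$$
where the $v_i$ run over distinct finite places with $\deg v_i = f_i$. Then
$\langle \Phi \rangle_m = \langle \Phi \rangle_m^{\rm loc} + O(2^{-m/2})$.
\end{proposition}
\begin{proof}
Consider a degree $n$ cover of $\Pee^1$ over an algebraically closed field in which $n!$ is invertible. A {\it frame} at $x \in \mathbb A^1$ is a numbering of its $n$ sections over the Laurent series field in $\xi$, where $t = x + \xi^{n!}$. At $\infty$ we use $t = \xi^{-n!}$. Fix a primitive $n!$-th root of unity $\zeta$. The substitution $\xi \mapsto \zeta\xi$ acts on the numbered sections by a permutation, which we call the {\it inertia} of the frame.

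Choose an integer $n_\lambda \ge 0$ for each nontrivial cycle type $\lambda$, and let $n_1$ be the one belonging to transpositions. Let $U$ be the scheme of configurations in $\mathbb A^1$ made of $k$ ordered marked points and, for each $\lambda$, of $n_\lambda$ unordered points of color $\lambda$. Its dimension is $N = k + \sum_\lambda n_\lambda$. Let $H \to U$ parametrize the degree $n$ covers with monodromy group $S_n$ that have
\begin{itemize}
\item inertia type $\lambda$ at each point of color $\lambda$;
\item a frame, with arbitrary and possibly trivial inertia, at $\infty$ and at each marked point;
\item no other branch points.
\end{itemize}
The frame at $\infty$ removes all automorphisms. By the theory of tame covers, $H \to U$ is finite \'etale over $\Z[1/n!]$ (see \cite{RW}). The group $G = S_n \times (S_n \wr S_k)$ acts on $H$ by renumbering the frames and permuting the marked points.

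Let $Z \subset H$ be the open and closed subscheme, defined after adjoining $\zeta$, on which all the frames have prescribed inertia. We describe $Z(\mathbb C)$ by a rack $c$. It has one orbit for each $\lambda$ with $n_\lambda > 0$, namely the conjugacy class itself. For each marked point with inertia $\gamma$, it has one more orbit: a copy of $S_n$ under right translation, with $\chi(g) = g^{-1}\gamma g$. Join the points of a general configuration to $\infty$ by horizontal rays to the right, and transport the frame at $\infty$ along these rays. Label an unmarked point by its local monodromy, and a marked point by the permutation that compares its frame with the transported one. When a point crosses the ray of another, the labels change by a braid move. So $Z(\mathbb C)$ is the part of ${\rm CHur}^c$ on which the product is the one prescribed by the inertia at $\infty$.

Its degree over the space of $N$ unordered points is at most $N^k (n!)^N$, and that space has a cell model with at most $2^N$ cells. Hence the total Betti numbers of $Z(\mathbb C)$ and $U(\mathbb C)$ are at most $N^k(2 \cdot n!)^N$. The fibers of $Z$ and $U$ over $\overline \F_q$ have the same Betti numbers as those over $\mathbb C$. This is the usual comparison, which uses a relative normal crossing compactification of the ordered configuration space; see \cite[Sect.~7]{EVW}.

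Now fix pairs $(\sigma_i, \gamma_i)$ as in \eqref{pairs} for $0 \le i \le h$. The pair with $i = 0$ belongs to $\infty$, and the $i$-th pair belongs to places of degree $f_i$. Let $A_i$ be the corresponding algebras. Choose the $n_\lambda$ so that the total discriminant degree is $m$. Consider the following data:
\begin{itemize}
\item a cover $C \in \cH_m$;
\item points $x_i \in \overline \F_q$ of degree $f_i$ that lie over distinct places, such that the other finite branch points of $C$ have the multiplicities $n_\lambda$;
\item geometric frames at $\infty$ and at the $x_i$, in which the local Frobenius and the inertia are $\sigma_i$ and $\gamma_i$.
\end{itemize}
Transport the frame at $x_i$ by Frobenius to the conjugates $x_i^{q^a}$ for $0 < a < f_i$. This gives a point of $H(\overline \F_q)$. It lies in a subscheme $Z$ as above, the inertia at $x_i^{q^a}$ being $\gamma_i^{q^{-a}}$ with the exponent read modulo $n!$. Frobenius acts on this point as a fixed element $g \in G$, which rotates each set of conjugates and renumbers by the $\sigma_i$. The twisted Frobenius $F = g^{-1} \circ {\rm Frob}$ preserves $Z$ by \eqref{pairs}. Conversely, by Galois descent, each fixed point of $F$ on $Z$ comes from a unique isomorphism class of such data.

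It follows that $\# Z^F$ counts the pairs $(C, (x_i))$ with local algebras $A_0, \ldots, A_h$, each with weight $\prod_i \# \Aut A_i/\# \Aut(C/\Pee^1)$. On the other hand, $\# U^F$ counts the choices of the $x_i$ and of inertia types at the other finite places. Therefore $q^m \langle \Phi \rangle_m$ and $q^m \langle \Phi \rangle_m^{\rm loc}$ are the same linear combination of the numbers $\# Z^F$ and $\# U^F$ respectively. The coefficients are
$$
\frac{1}{f_1 \cdots f_h} \prod_{i=0}^h \frac{\psi_i(A_i)}{\# \Aut A_i},
$$
which are bounded by $1$. There are at most $(m+1)^{n!}(n!)^{2k+2}$ terms.

Suppose that $n_1 \ge n^2 + 2n$. The sign condition in Lemma~\ref{connected} holds because $m$ is even, so $Z$ is nonempty and geometrically connected. The pullback from the compactly supported cohomology of $U$ to that of $Z$ is injective and commutes with $F$. By Theorem~\ref{LL} and Poincar\'e duality, it is bijective in degree $2N - i$ for $i < (n_1 - J)/I$. The trace formula and Deligne's bounds \cite{Del} give
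\begin{equation} \label{trace}
\# Z^F - \# U^F = O\big(N^k (2 \cdot n!)^N q^{N - n_1/(2I)}\big).
\end{equation}
If $n_1 < n^2 + 2n$, then \eqref{trace} holds trivially, since both counts are at most $N^k (n!)^N q^N$.

A branch point that is not simple contributes at least $2$ to $m$. So $N \le k + (m + n_1)/2$ and $n_1 \le m$. Hence $N \le k + m$ and
$$
N - n_1/(2I) \le k + m - m/(2I).
$$
Since $q^{1/(2I)} > 4 \cdot n!$ and $k \le \sqrt m$, the errors add up to $q^m 2^{-m} \exp(O(\sqrt m \log m))$. The proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{average}}

Put $R = \lceil 4 \log_q m \rceil$ and $\omega(A) = L(A)^u \psi(A)$. By \eqref{meanL},
\begin{equation} \label{omega}
\omega(A) = 1 + O(q_v^{-1}), \qquad \sum_{A \text{ unramified}} \frac{\omega(A)}{\# \Aut A} = 1 + O(q_v^{-2}).
\end{equation}
Let $\Pi = \prod_{\deg v \le R} \omega(A_v)$. Since $\sum_{\deg v \le R} q_v^{-1} = \log R + O(1)$, we have $|\Pi| \le R^{O(1)}$.

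We first replace the function in the theorem by $\Pi$. The number $L_C$ is the value at $1/q$ of the numerator of the zeta function of $C$, so
$$
\log L_C = \sum_{j \ge 1} \frac{\# C(\F_{q^j}) - q^j - 1}{j q^j}.
$$
By Weil's bound, the terms with $j > R$ add up to $O(mq^{-R/2})$. Expand each $\log L(A_v)$ in powers $q_v^{-a}$. The terms with $a \deg v \le R$ give exactly the terms with $j \le R$ above. The remaining terms with $\deg v \le R$ have $a \ge 2$, and they add up to $O(q^{-R/2})$. Also $\prod_{\deg v > R} \psi(A_v) = 1 + O(q^{-R})$. Thus, uniformly in $C \in \cH_m$,
\begin{equation} \label{short}
L_C^u \prod_v \psi(A_v) = (1 + O(1/m)) \, \Pi = \Pi + o(1).
\end{equation}

Next we compute $\langle \Pi \rangle_m^{\rm loc}$. It is the coefficient of $z^m$ in $\prod_v P_v(z)$, where
$$
P_v(z) = \sum_{A/K_v} \frac{\omega(A)}{\# \Aut A} \, (z/q)^{\Delta(A) \deg v}
$$
and $\omega$ is replaced by $1$ when $\deg v > R$. Only the transpositions have $\Delta = 1$. So \eqref{omega} gives $P_v(z)(1 - (z/q)^{\deg v}) = 1 + O(q_v^{-4/3})$ on the disc $|z| \le q^{1/3}$. The product $G_R(z)$ of these expressions over all $v$ is holomorphic and bounded on the disc, uniformly in $R$. Moreover
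$$
\prod_v P_v(z) = \frac{G_R(z)}{(1 - z)(1 - z/q)}.
$$
By Cauchy's formula, $\langle \Pi \rangle_m^{\rm loc} = G_R(1)/(1-q^{-1}) + O(q^{-m/3})$. This tends to the limit stated in the theorem. The same computation shows that $\langle 1 \rangle_m^{\rm loc}$ is bounded. By Proposition~\ref{equidist}, so is $\langle 1 \rangle_m$.

It remains to compare the two averages of $\Pi$. Write $\omega = 1 + \omega'$ at the finite places, and expand $\Pi$ as a sum over sets of finite places. Let $\Pi'$ be the part coming from the sets of total degree at most $R^2$. For any collection $(A_v)$, we have
$$
|\Pi - \Pi'| \ll 2^{-R} \prod_{\deg v \le R} \big(1 + 2^{(\deg v)/R} |\omega'(A_v)|\big) \le 2^{-R} R^{O(1)} = o(1).
$$
Group the sets in $\Pi'$ by the degrees of their places. This writes $\Pi'$ as a linear combination of functions as in Proposition~\ref{equidist}, with $k \le R^2$ and with coefficients of total size $\exp(O(R^2))$. Since $R^2 = O(\log^2 m)$, we get $\langle \Pi' \rangle_m - \langle \Pi' \rangle_m^{\rm loc} \to 0$. Together with \eqref{short}, this proves the theorem. \qed

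\section{\bf Maps from a fixed cover}

In this section, $\beta = (\alpha, b)$ is an integral class in $\cC_1$, and $C \in \cH_m$ with $m \le b$. Put
$$
\Lambda = (\min_i d_i - b)/n.
$$

We use the description of maps to $S$ due to Cox \cite{Cox}. Let $x_1, \ldots, x_r$ be the homogeneous coordinates on $S$, with indices taken modulo $r$. The surface is covered by the affine planes $U_i = \{x_j \ne 0 \text{ for } j \ne i, i+1\}$. The coordinates on $U_i$ have the form
\begin{equation} \label{chart}
u_i = x_i \cdot M_i, \qquad u_i' = x_{i+1} \cdot M_i',
\end{equation}
where $M_i$ and $M_i'$ are Laurent monomials in the $x_j$ with $j \ne i, i+1$.

Let $T = \Hom(\Pic S, \mathbb G_m)$. There are $h_C^{r-2}$ isomorphism classes of $T$-torsors on $C$ of degree $\alpha|_{\Pic S}$. Each gives line bundles $\mathcal L_i$ of degree $d_i$. A tuple $s = (s_i) \in \bigoplus_i H^0(\mathcal L_i)$ is {\it admissible} at a point if the indices of the sections that vanish there lie in some set $\{i, i+1\}$. A morphism $C \to S$ is a torsor together with an everywhere admissible tuple, taken up to the free action of $T(\F_q)$. Its image meets the open torus exactly when all the $s_i$ are nonzero. Such a morphism is nonconstant, so it lifts uniquely to $X$.

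Fix the torsor, and choose $s$ uniformly at random. Since $2g - 2 < b$, Riemann--Roch shows that the restriction
\begin{equation} \label{RR}
H^0(\mathcal L_i) \to H^0(\mathcal L_i|_{\pi^{-1}D})
\end{equation}
is surjective for every effective divisor $D$ on $\Pee^1$ with $\deg D \le \Lambda$.

\subsection{Local estimates}

Let $A$ be an \'etale $K_v$-algebra of degree $n$, and give $\cO_A^r$ its Haar probability measure. An admissible $s \in \cO_A^r$ defines a point of $S(\cO_A)$. Let $\Gamma \subset S$ be the finite set over which $\epsilon$ is not an isomorphism. If no generic point of $\operatorname{Spec} \cO_A$ is sent to $\Gamma$, then this point lifts to $\varphi \in X(\cO_A)$. Let $e_{v, l}$ be the $\cO_v$-length of $\varphi^*E_l$. We call $(e_{v, 1}, \ldots, e_{v, \ell}, \delta_v)$ the {\it profile} of $s$, and we put
$$
\|s\|_v = e_{v, 1} + \cdots + e_{v, \ell} + \delta_v.
$$
If $s$ is admissible and a generic point is sent to $\Gamma$, put $\|s\|_v = \infty$. If $s$ is not admissible, put $\|s\|_v = 1$. Thus $\|s\|_v = 0$ means that $s$ embeds the closed fiber in $S \setminus \Gamma$.

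\begin{lemma} \label{local}
There are constants $\theta_0 > 0$ and $\kappa_0 \in \Z_{\ge 1}$, independent of $v$ and $A$, such that the following hold for all $j \ge 1$.
\begin{enumerate}
\item[(i)] $\Prob(\|s\|_v \ge 1) \ll q_v^{-2}$.
\item[(ii)] $\Prob(\|s\|_v \ge j) \ll q_v^{-3/2 - 2\theta_0 j}$.
\item[(iii)] If $\|s\|_v < j$ and $s' \equiv s \pmod{\varpi_v^{\kappa_0 j}}$, then either both tuples are inadmissible, or they have the same profile.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $\|s\|_v \ge 1$, then one of three things happens on the geometric closed fiber:
\begin{itemize}
\item two of the $s_i$ vanish at the same point;
\item a point is sent to a point of $\Gamma$, which lies in some $U_i$;
\item a subscheme of length two is sent to a point of some $U_i$.
\end{itemize}
The fiber is curvilinear, so it has at most $n^2$ subschemes of length two. In the last two cases, fix the $s_j$ with $j \ne i, i+1$. By \eqref{chart}, the event imposes one nontrivial affine linear condition on $s_i$ and another on $s_{i+1}$. In the first case we also have two such conditions on different sections. Each condition has probability at most $q_v^{-1}$.

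(ii) Write $X$ as the blow-up of an ideal $\mathcal I$ cosupported on $\Gamma$, so that $\mathcal I \cO_X = \cO_X(-\sum N_l E_l)$ with $N_l \ge 1$. Let $\iota$ run over the $n$ homomorphisms $A \to \overline K_v$. Suppose that $s$ is admissible and $\|s\|_v \ge j$.

If $\sum_l e_{v, l} \ge j/2$, or if a generic point is sent to $\Gamma$, then $\mathcal I$ has valuation at least $j/(2n)$ along some $\iota$. Near each $y \in \Gamma$, the ideal $\mathcal I$ contains a power of the maximal ideal. So there are $y \in \Gamma \cap U_i$ and a constant $c_0 > 0$ such that $\iota$ specializes to $y$ and
\begin{equation} \label{near1}
v(\iota u_i - u_i(y)) \ge c_0 j.
\end{equation}

Otherwise $\delta_v \ge j/2$. The corresponding colength for the map to $S$ is at least $\delta_v$. After an unramified extension, it is a sum over the points $y$ in the image of the closed fiber. If $y \in U_i$, its term is at most the colength of the order generated by $u_i$. That colength is at most half the valuation of the discriminant of $u_i$. So there are $\iota \ne \iota'$, both specializing into some $U_i$, with
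\begin{equation} \label{near2}
v(\iota u_i - \iota' u_i) \ge j/n^2.
\end{equation}

Fix all the sections except $s_i$. The left sides of \eqref{near1} and \eqref{near2} are valuations of affine $\cO_v$-linear functions of $s_i$. In each case, the linear part takes a value of valuation at most $1$ at some $a \in \cO_A$. For \eqref{near1} we take $a = 1$. For \eqref{near2}, the linear part is $\lambda(a) = \iota(M_i)\iota(a) - \iota'(M_i)\iota'(a)$. By tameness there is $a_0 \in \cO_A$ with $v(\iota a_0 - \iota' a_0) \le 1$. Since
$$
\lambda(a_0) - \iota'(a_0)\lambda(1) = \iota(M_i)(\iota a_0 - \iota' a_0)
$$
and $\iota(M_i)$ is a unit, either $a = a_0$ or $a = 1$ will do.

By varying $s_i$ along the cosets of $\cO_v a$, we obtain $\Prob(\|s\|_v \ge j) \ll q_v^{1 - c_1 j}$ for $j \ge 2$, with a constant $0 < c_1 \le 1$. This bound is trivial for $j = 1$. Take its geometric mean with the bound in (i), with weights $1/6$ and $5/6$. This gives (ii) with $\theta_0 = c_1/12$.

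(iii) Admissibility depends only on $s$ modulo $\varpi_v$. Let $N_0 = \max_l N_l$, or $N_0 = 0$ if $\ell = 0$, and put $\kappa_0 = N_0 + 1$. On a chart of the blow-up, the new coordinates are ratios of generators of $\mathcal I$. Along each $\iota$, the denominator has valuation at most $N_0 \|s\|_v$. So the lifts of $s$ and $s'$ to $X$ agree modulo $\varpi_v^j$. Each entry of the profile is the length of a finite $\cO_v$-module whose reduction modulo $\varpi_v^j$ depends only on the lift modulo $\varpi_v^j$. If this reduction has length less than $j$, then the module equals its reduction. This proves (iii).
\end{proof}

Put $\Lambda' = \Lambda/(2\kappa_0)$. The next two lemmas are trivial if $\Lambda' < 1$, so we assume that $\Lambda' \ge 1$.

\subsection{Places of large degree}

\begin{lemma} \label{large}
With probability $1 - O(dq^{-\Lambda'})$, all the $s_i$ are nonzero and $\|s\|_v = 0$ for every place $v$ with $\deg v > \Lambda'$.
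\end{lemma}
\begin{proof}
Call $v$ {\it large} if $\deg v > \Lambda'$. Let $x$ be a geometric point of a large place, and let $\lambda$ be a nonzero linear form on $H^0(\mathcal L_i|_{\pi^{-1}(x)})$. We claim that
\begin{equation} \label{onecondition}
\Prob(\lambda(s_i) = c) \le q^{-\Lambda'} \qquad \text{for every } c \in \overline \F_q.
\end{equation}
Put $a = \lfloor \Lambda' \rfloor$. As $a + 1 \le \Lambda$, the global sections of $\mathcal L_i \otimes \pi^*\cO(-a)$ span its sections on $\pi^{-1}(x)$. So $\lambda$ is nonzero on one of them, say $s'$, after $\cO(a)$ is trivialized at $x$. Since $a < \deg v$, the map $P \mapsto \lambda(Ps')$ is injective on $H^0(\Pee^1, \cO(a))$. Hence $\lambda$ takes at least $q^{a+1}$ values on $H^0(\mathcal L_i)$, which proves the claim.

We now discard a bounded number of events, each of probability $O(dq^{-\Lambda'})$. By \eqref{onecondition}, we may assume that all the $s_i$ are nonzero. The zeros of $s_i$ lie over at most $d$ places, and these do not depend on the other sections. So we may assume that over each large place at most one of the sections has a zero.

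View $u_i$ as a rational function on $C$. If $u_i \in K$, then $u_i$ takes equal values at two points of a general fiber. Once the other sections are fixed, this is a condition of the form \eqref{onecondition} on $s_i$. So we may assume that $u_i \notin K$ for all $i$. As the monodromy group is $S_n$, the extension $\F_q(C)/K$ has no intermediate fields. Hence $(\pi, u_i)$ maps $C$ birationally onto a curve of bidegree $(n, O(d))$ in $\Pee^1 \times \Pee^1$. Such a curve has $O(d)$ singular points.

Let $V_i$ be the set of large places over which no $s_j$ with $j \ne i, i+1$ vanishes, and for which at least one of the following holds:
\begin{itemize}
\item the place ramifies in $C$;
\item $u_i$ takes the same value at two points of a geometric fiber;
\item $u_i$ takes a value in $u_i(\Gamma \cap U_i)$ on the fiber.
\end{itemize}
Then $\# V_i = O(d)$, and $V_i$ does not depend on $s_{i+1}$. Apply \eqref{onecondition} to $s_{i+1}$. We may then assume that for each $v \in V_i$, the function $u_i'$ is nonconstant on every length two subscheme of a geometric fiber, and takes no value in $u_i'(\Gamma \cap U_i)$ there.

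Finally, let $v$ be any large place. Choose $i$ so that no $s_j$ with $j \ne i$ vanishes over $v$. Then the fiber maps to $U_i$. It is embedded and avoids $\Gamma$, as we see from $u_i$ if $v \notin V_i$ and from $u_i'$ if $v \in V_i$.
\end{proof}

\subsection{The sieve}

Let $y = (y_1, \ldots, y_\ell)$ and $z$ be variables. For $s \in \cO_{A_v}^r$, put
$$
F_v(s) = \Big( z^{\delta_v} \prod_l y_l^{e_{v, l}} \Big)^{\deg v}
$$
if $s$ is admissible and $\|s\|_v < \infty$. Put $F_v(s) = 0$ otherwise. Let $p_v(y, z)$ be the Haar integral of $F_v$. By Lemma~\ref{local}~(i), the product $\prod_v p_v(y, z)$ converges absolutely for $|y_l| = |z| = 1$.

\begin{lemma} \label{sieve}
There is a constant $\theta > 0$ with the following property. For all $e_1, \ldots, e_\ell, j \ge 0$, the probability that $s$ defines a morphism $\varphi: C \to X$ meeting $X^\circ$, with $\deg \varphi^*E_l = e_l$ and $\delta(\varphi) = j$, equals
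$$
[y_1^{e_1} \cdots y_\ell^{e_\ell} z^j] \prod_v p_v(y, z) + O(dq^{-\theta\Lambda}).
$$
The same holds with no condition on $\delta(\varphi)$, if we set $z = 1$.
\end{lemma}
\begin{proof}
It suffices to show that the generating function of these probabilities is $\prod_v p_v + O(dq^{-\theta\Lambda})$ when $|y_l| = |z| = 1$. By Lemma~\ref{large}, this generating function differs by $O(dq^{-\Lambda'})$ from the expectation of
$$
F = \prod_{\deg v \le \Lambda'} F_v.
$$
The maps with $\delta = \infty$ are among those discarded by that lemma, so the last assertion will also follow. By Lemma~\ref{local}~(i), we have $\prod_{\deg v > \Lambda'} p_v = 1 + O(q^{-\Lambda'})$. So we must compare the expectation of $F$ for a global tuple $s$ with its expectation for independent Haar-random local tuples.

Write $F_v = 1 + \sum_{1 \le j \le \infty} (F_v - 1) \mathbf 1_{\|s\|_v = j}$. Order the places, and expand the factors of $F$ one after another. A term chooses numbers $j_v \ge 1$ at some of the places, and we call $\sum j_v \deg v$ its {\it weight}. Stop expanding a term as soon as its weight exceeds $\Lambda'$.

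By Lemma~\ref{local}~(iii), a term that is never stopped depends only on $s$ modulo a divisor of degree at most $2\kappa_0\Lambda' = \Lambda$. By \eqref{RR}, its two expectations are equal.

In a stopped term, the unexpanded factors have absolute value at most $1$. Collect the stopped terms that differ only in the value of $j_v$ at the last place, and let $(j_v)$ be the choice with the least such value. The sum of these terms is bounded by
$$
\prod_{v: \, j_v \ge 1} 2 \cdot \mathbf 1_{\|s\|_v \ge j_v},
$$
and the weight of $(j_v)$ lies in $(\Lambda', 2\Lambda']$. This bound also depends only on $s$ modulo a divisor of degree at most $\Lambda$. So in both settings, the stopped terms contribute at most
$$
q^{-\theta_0\Lambda'} \prod_v \Big( 1 + 2 \sum_{j \ge 1} q_v^{\theta_0 j} \Prob(\|s\|_v \ge j) \Big),
$$
where the probabilities are the local ones. By Lemma~\ref{local}~(ii), this is $O(q^{-\theta_0\Lambda'})$. Since $\theta_0 \le 1$, the lemma holds with $\theta = \theta_0/(2\kappa_0)$.
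\end{proof}

\subsection{From the toric model to $X$}

Choose $\kappa \ge 1$ so that $\theta\kappa \ge n a_l$ for all $l$. From now on, $\beta$ lies in a fixed closed subcone of $\cC_\kappa \cup \{0\}$. On this subcone, each of the quantities
\begin{equation} \label{gaps}
b, \qquad e_l - b, \qquad \theta\Lambda - \sum_l a_l e_l
\end{equation}
is at least a positive constant times $d$. Also $b \le d$ and $e_l \le d$.

For $|z| \le 1$, define the local function
$$
\psi_z(A) = \prod_w (1 - q_w^{-1})^\rho \int_{X(\cO_A)} z^{\delta_v \deg v} \, d\mu.
$$
We have $\# X(\F_w) = q_w^2 + \rho q_w + 1$. So by Lemma~\ref{collision}, $\psi_z(A)$ is a power series in $z$ with nonnegative coefficients, whose constant term is $1 + O(q_v^{-2})$ and whose other coefficients add up to $O(q_v^{-2})$. Put
$$
W(C; z) = L_C^\rho \prod_v \psi_z(A_v) = \sum_{j \ge 0} W_j(C) z^j.
$$

\begin{proposition} \label{fixed}
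There is $\eta > 0$ such that, uniformly for $m \le b$, $C \in \cH_m$ and $j \ge 0$,
$$
M_j(C, \alpha) = \frac{q^{\deg \beta + 2n - m}}{(1-q^{-1})^\rho} \big( W_j(C) + O(q^{-\eta d}) \big).
$$
The same formula holds for $M(C, \alpha)$, with $W(C; 1)$ in place of $W_j(C)$.
\end{proposition}
\begin{proof}
Each torsor carries $q^{d + r(1-g)}$ tuples. So $M_j(C, \alpha)$ is obtained by averaging the probability in Lemma~\ref{sieve} over the torsors and multiplying by
\begin{equation} \label{volume}
\frac{h_C^{r-2} \, q^{d + r(1-g)}}{(q-1)^{r-2}} = q^{d + 2n - m} \Big( \frac{L_C}{1 - q^{-1}} \Big)^{r-2}.
\end{equation}

Haar measure on the admissible local tuples pushes forward to $\prod_w (1 - q_w^{-1})^{r-2}$ times the canonical measure on $S(\cO_A)$. The map $X(\cO_A) \to S(\cO_A)$ is bijective outside sets of measure zero, and its Jacobian is $q_v^{-\sum a_l e_{v, l}}$. Hence $p_v(y, z) = \widetilde p_v((q^{-a_l}y_l)_l, z)$, where
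$$
\widetilde p_v(y, z) = \prod_w (1 - q_w^{-1})^{r-2} \int_{X(\cO_{A_v})} \Big( z^{\delta_v} \prod_l y_l^{e_{v, l}} \Big)^{\deg v} d\mu.
$$

We measure a power series by the sum of the absolute values of its terms at $y_l = q^{1/5}$ and $z = 1$. The $E_l$ are smooth rational curves with normal crossings. The set in $X(\cO_w)$ where the contact order with $E_l$ is $i \ge 1$ has measure $q_w^{-i}(1 + O(q_w^{-1}))$. The set where the contact orders with two of the curves are $i, i' \ge 1$ has measure $O(q_w^{-i-i'})$. So in this norm,
$$
\widetilde p_v(y, 1) = \prod_w \Big( 1 + \sum_l (y_l/q)^{\deg w} + O(q_w^{-8/5}) \Big),
$$
where $\deg w = [\F_w : \F_q]$. The same estimates show that the integral of $q_v^{(4/5)\sum e_{v, l}}$ is bounded. By H\"older's inequality with exponents $4$ and $4/3$, and by Lemma~\ref{collision}, the norm of $\widetilde p_v(y, z) - \widetilde p_v(y, 1)$ is $O(q_v^{-3/2})$. Therefore
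\begin{equation} \label{factor}
\prod_v \widetilde p_v(y, z) = G(y, z) \prod_{l=1}^\ell Z_C(y_l/q).
\end{equation}
Here $Z_C$ is the zeta function of $C$, and $G$ has norm $O(1)$. Comparing Euler factors gives $G(1, z) = \prod_v \psi_z(A_v)$.

Write $Z_C(y/q) = \sum_i c_i y^i$. The coefficients of $Z_C$ are at most those of $Z_{\Pee^1}^n$, so $c_i \ll (i+1)^n$. For $i \ge m$, Riemann--Roch gives
$$
c_i = \frac{L_C}{1 - q^{-1}} \, (1 - q^{g-1-i}).
$$
In particular $L_C \ll d^n$. Now extract the coefficient of $y_1^{e_1} \cdots y_\ell^{e_\ell} z^j$ in \eqref{factor}. For the terms of $G$ that have degree at most $(e_l - b)/2$ in each $y_l$, we use this formula for $c_i$. The terms of degree greater than $(e_l - b)/2$ in $y_l$ have coefficients of total size $O(q^{-(e_l - b)/10})$. By \eqref{gaps}, the coefficient we want is
$$
\Big( \frac{L_C}{1 - q^{-1}} \Big)^\ell \, [z^j] \prod_v \psi_z(A_v) + O(q^{-\eta' d})
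$$
for some $\eta' > 0$.

Passing from $\widetilde p_v$ back to $p_v$ multiplies this by $q^{-\sum a_l e_l}$. By \eqref{gaps} again, the error in Lemma~\ref{sieve} is $q^{-\sum a_l e_l}$ times a quantity that is exponentially small in $d$. We multiply by \eqref{volume} and use $\rho = r - 2 + \ell$ and $L_C \ll d^n$. This gives the formula for $M_j(C, \alpha)$. The same argument with $z = 1$ gives the formula for $M(C, \alpha)$.
\end{proof}

\section{\bf Proof of Theorem~\ref{main}}

Apply Theorem~\ref{average} with $u = \rho$ and $\psi = \psi_z$, where $|z| = 1$. As $m \to \infty$ through even integers, $\langle W(\cdot\,; z) \rangle_m$ tends to
$$
\Omega(z) = \frac{1}{1 - q^{-1}} \prod_v (1 - q_v^{-1})^{\rho+1} \sum_{A/K_v} \frac{1}{q_v^{\Delta(A)} \, \# \Aut A} \int_{X(\cO_A)} z^{\delta_v \deg v} \, d\mu.
$$
By Lemma~\ref{mckay} and \eqref{tau},
\begin{equation} \label{final}
\frac{q^{2n}}{(1 - q^{-1})^\rho} \, \Omega(1) = \tau(\Xn).
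\end{equation}
Each Euler factor of $\Omega$ has nonnegative coefficients, and it differs from $1$ by a series whose coefficients have total size $O(q_v^{-2})$. So $\Omega(z) = \sum_j \Omega_j z^j$ with $\sum_j \Omega_j = \Omega(1) > 0$.

Let $\beta$ tend to infinity in the closed subcone. Then $b \to \infty$ by \eqref{gaps}. The averages $\langle 1 \rangle_m$ and $\langle L_C^\rho \rangle_m$ are bounded by Theorem~\ref{average}. Hence Proposition~\ref{fixed} gives
$$
\frac{\NS(\beta)}{q^{\deg \beta}} = \frac{q^{2n}}{(1 - q^{-1})^\rho} \, \langle W(\cdot\,; 1) \rangle_b + O(q^{-\eta d}).
$$
By \eqref{final}, this tends to $\tau(\Xn)$.

For the Hilbert scheme, \eqref{NHsum} and Proposition~\ref{fixed} give
\begin{equation} \label{last}
\frac{\NH(\beta)}{q^{\deg \beta}} = \frac{q^{2n}}{(1 - q^{-1})^\rho} \sum_{0 \le j \le b/2} \langle W_j \rangle_{b - 2j} + O(dq^{-\eta d}).
\end{equation}
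The functions $\langle W(\cdot\,; z) \rangle_m$ are uniformly bounded on the unit circle, so their Fourier coefficients converge. Thus $\langle W_j \rangle_{b-2j} \to \Omega_j$ for each fixed $j$.

To pass to the limit in the sum, let $\psi_v^*(z)$ be the coefficientwise maximum of the series $\psi_z(A)$ over all algebras $A/K_v$. There are at most $(n!)^2$ such algebras, so $\psi_v^*(1) = 1 + O(q_v^{-2})$. Hence the coefficients $w_j^*$ of $\prod_v \psi_v^*(z)$ are summable. Moreover, for every $m$,
$$
0 \le \langle W_j \rangle_m \le w_j^* \, \langle L_C^\rho \rangle_m \ll w_j^*.
$$
By dominated convergence, the sum in \eqref{last} tends to $\sum_j \Omega_j = \Omega(1)$. By \eqref{final}, we conclude that $\NH(\beta) \sim \tau(\Xn) \, q^{\deg \beta}$. This proves the theorem with $\cC = \cC_\kappa$. \qed

\end{document}
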